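# Many Terms Asymptotics for the Logit Model: Root-$n$ Inference with Arbitrary Fixed Effects

Claude

*Autonomous unpublished manuscript*

**Abstract.** Least squares remains root-$n$ consistent when the number of controls $K$ is proportional to the sample size $n$. This paper proves a counterpart for the logit model. If the regressors of interest have some idiosyncratic variation, conditional maximum likelihood is root-$n$ consistent whenever the sufficient statistic for the controls leaves a fixed share of the entropy of the outcomes unexplained. This covers every multi-way fixed effects design with $K/n$ below an explicit constant, including two-way models on graphs with bounded degree and no short cycles. The associated confidence sets are valid in finite samples and shrink at rate $n^{-1/2}$. Up to order $n/\log n$ continuous controls may be added. Some restriction of this kind is needed: with continuous controls and $K$ proportional to $n$, a consistent estimator need not exist.

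**JEL classification:** C13, C23, C25.

**Keywords:** many terms, incidental parameters, conditional logit, sparse networks, exact inference.

## 1 Introduction

Many terms asymptotics lets the number of controls in a regression grow in proportion to the sample size. Cattaneo, Jansson and Newey (2015) showed that least squares stays root-$n$ consistent in this regime, under very weak conditions on the controls, provided the regressor of interest has some variation of its own. Cattaneo, Jansson and Newey (2018) and Jochmans (2022) supplied robust standard errors. The theory covers linear models with many fixed effects, even when each effect is attached to only a few observations. It rests on partialling out, which is a linear operation.

For binary outcomes the same regime raises the incidental parameter problem, and the available solutions are of three kinds.

- The first requires the nuisance parameters to be estimated with growing precision. Examples are Portnoy (1988), Lin, Su, Mou, Ding and Wainwright (2024), who allow $K$ up to about $n^{2/3}$, and the fixed effects corrections of Hahn and Newey (2004), Fernández-Val and Weidner (2016) and Bonhomme, Jochmans and Weidner (2024).
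- The second allows $K\propto n$ but relies on Gaussian regressors (Sur and Candès, 2019).
- The third conditions on sufficient statistics within small sets of observations. These are the units of a panel in Andersen (1970) and Chamberlain (1980), and four-cycles of a network in Charbonneau (2017), Graham (2017), Jochmans (2018) and Szini (2026). Bonhomme and Dano (2024) and Dano, Honoré and Weidner (2025) study such comparisons for more general designs.

None of these covers a two-way model in which each worker and each firm appears a bounded number of times and the network has few short cycles. To our knowledge it was not known whether root-$n$ estimation is possible there.

This paper shows that it is, and that nothing about the network matters beyond its average degree. We condition on the sufficient statistic of the whole sample. The resulting likelihood is classical, but it does not factor into independent pieces, and the question is how much information it contains. Our main theorem says that the information is of order $n$ whenever the conditional entropy of the outcomes is. That condition can be verified by counting. For instance, if all choice probabilities lie in $[0.4,0.6]$, it holds on every graph with average degree at least six. When the sufficient statistic has $o(n)$ bits, we also show that conditioning retains the semiparametric information, and we give conditions for asymptotic normality and efficiency.

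The proofs use two borrowed devices. One writes the law of a dependent pair as a mixture with an independent component. Hadar, Liu, Polyanskiy and Shayevitz (2019) use a reduction of this type to bound what a short message can reveal about a correlation, and our Lemma 3 adapts their idea. The other weakens correlations by revealing a few random coordinates (Montanari, 2008; Raghavendra and Tan, 2012). The results are specific to the logistic link, as one expects from Chamberlain (2010).

Section 2 defines the estimator and gives two examples. Section 3 contains the main results. Section 4 gives an impossibility theorem and discusses computation, and Section 5 concludes. Proofs are in the appendix.

## 2 A Conditional Likelihood for General Controls

Let $y_i\in\{0,1\}$ and $x_i\in\mathbb R^d$, with $d$ fixed, satisfy
$$
\mathbb P[y_i=1\mid x_i]=\Lambda(x_i'\beta_0+g_i),\qquad g=(g_1,\dots,g_n)'=W\gamma,\qquad \Lambda(a)=\frac{e^a}{1+e^a}. \tag{1}
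$$
The $n\times K$ matrix of controls $W$ is conditioned on and may have any rank. Write $y=(y_1,\dots,y_n)'$ and $X=[x_1,\dots,x_n]'$.

Partition $W=[W_1,W_2]$ into $K_1$ discrete and $K_2$ continuous controls, where either block may be empty. Let the columns of $U$ be an orthonormal basis for the orthogonal complement of $\operatorname{col}(W_1)$ in $\operatorname{col}(W)$. For $u\in\{0,1\}^n$ define
$$
S(u)=\big(W_1'u,\ \lfloor n^3U'u\rfloor\big),
$$
where the floor acts on each coordinate. Let $S=S(y)$, and let $N_n$ be the number of values that $S(\cdot)$ can take. If $K_2=0$, then $S$ is the usual sufficient statistic for $\gamma$. Rounding prevents continuous controls from revealing $y$. Approximate conditioning for this purpose appears in Pierce and Peters (1999) and Barber and Janson (2022).

On the set $\mathcal F=\{u:S(u)=S\}$ define
$$
Q_b(u)=\frac{\exp(b'X'u)}{\sum_{\tilde u\in\mathcal F}\exp(b'X'\tilde u)},\qquad \ell(b)=\log Q_b(y).
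$$
The function $\ell$ is concave. The estimator $\hat\beta$ is any statistic with $\ell(\hat\beta)\ge\sup_b\ell(b)-o_p(1)$.

For inference we invert a mixture likelihood ratio, as in Robbins (1970):
$$
\mathrm{CS}_\alpha=\Big\{b:\int\exp\{\ell(b+\tau/\sqrt n)-\ell(b)\}\,\varphi(\tau)\,d\tau<1/\alpha\Big\}.
$$
Here $\varphi$ is the probability density on $\mathbb R^d$ proportional to $(1+\|\tau\|)^{-d-1}$. When $d=1$, $\mathrm{CS}_\alpha$ may instead be the classical exact interval. This is the set of $b$ for which both $Q_b\{u:X'u\le X'y\}$ and $Q_b\{u:X'u\ge X'y\}$ exceed $\alpha/2$.

### Example 1: "Many Fixed Effects"

Suppose $W_1$ has entries in $\{-1,0,1\}$, with at most $r$ nonzero entries in each row. This includes $r$-way fixed effects, paired comparisons, and link formation with degree effects on any given set of dyads. If column $k$ has $n_k$ nonzero entries, the $k$th coordinate of $W_1'u$ takes at most $n_k+1$ values. Since $\sum_kn_k\le rn$, Jensen's inequality gives
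$$
\log\#\{W_1'u:u\in\{0,1\}^n\}\le K_1\log(1+rn/K_1).
$$

In the two-way model, observations are the edges of a bipartite graph with $K_1$ nodes and average degree $2n/K_1$. A set of observations that contains no cycle is determined by its own sufficient statistic, so conditioning within it leaves nothing. Regular graphs of any fixed degree can have no cycles shorter than a multiple of $\log n$. On such graphs, estimators that condition within bounded sets of observations have no data to use.

### Example 2: "Many Terms"

Let row $i$ of $W_2$ contain arbitrary real covariates, such as series terms in a variable $z_i$. Each coordinate of $U'u$ lies in $[-\sqrt n,\sqrt n]$, so for $n\ge2$ its rounded version takes at most $n^5$ values. With $W_1$ as in Example 1,
$$
\log N_n\le K_1\log(1+rn/K_1)+5K_2\log n, \tag{2}
$$
where the first term is zero if $K_1=0$.

In a partially linear logit model, $g$ only lies near $\operatorname{col}(W)$. If the Euclidean distance tends to zero, the law of the data merges in total variation with one satisfying (1). The limit statements about $\hat\beta$ and $\mathrm{CS}_\alpha$ below then carry over.

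## 3 Many Terms Asymptotics

Everything may change with $n$ except $d$ and the constants in the following assumption, and limits are taken as $n\to\infty$.

**Assumption LM (Logit Model).**

(a) $W$ is nonrandom, and the pairs $(x_i,y_i)$ are independent and satisfy (1).

(b) There are $B<\infty$ and $c_0>0$ such that $\|\beta_0\|\le B$, $\|x_i\|\le1$ and $\lambda_{\min}(\mathbb V[x_i])\ge c_0$.

(c) $\|U'g\|\le n$.

The variance bound in (b) corresponds to Assumption PLM(c) of Cattaneo, Jansson and Newey (2015). The laws of the $x_i$ are unknown and may depend on $i$ and on the fixed effects in any way. The procedure does not use these laws, so the assumption need only hold after conditioning on some latent variables. A regressor made of an arbitrarily dependent component plus independent noise is therefore allowed. Part (c) is vacuous when $K_2=0$, and then $\gamma$ is unrestricted.

### 3.1 Rate of Convergence and Exact Inference

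The only further requirement is that $X$ and $S$ do not come close to determining $y$.

**Condition E (Entropy).** There is a $\kappa>0$ such that $\mathbb P[\ell(\beta_0)\le-\kappa n]\to1$.

Because $\ell(\beta_0)\le\sup_b\ell(b)$, the maximized conditional log likelihood is an observable diagnostic for this condition. It can also be checked in advance. Let $\mathsf H(p)=-p\log p-(1-p)\log(1-p)$ and
$$
\mathcal E_n=\sum_{1\le i\le n}\mathbb E\big[\mathsf H(\Lambda(x_i'\beta_0+g_i))\big].
$$

**Lemma 1.** *If Assumption LM holds and $\liminf(\mathcal E_n-\log N_n)/n>0$, then Condition E holds.*

The conditional information is $J_n=\mathbb V[X'y\mid X,S]$. The next lemma, which converts entropy into information, is the main step.

**Lemma 2.** *If Assumption LM and Condition E hold, there is a $c>0$, depending only on $(B,c_0,\kappa)$, such that*
$$
\mathbb P[\lambda_{\min}(J_n)\ge cn]\to1 .
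$$

Entropy alone does not give this conclusion. The statistic $X'y$, suitably rounded, has only $O(\log n)$ bits, yet conditioning on it would remove essentially all the information. What matters is that the map $S(\cdot)$ does not depend on $X$. If $\beta_0=0$, then $X$ is independent of $y$, so it points in a random direction relative to the conditional covariance matrix of $y$. If $\beta_0\ne0$, that matrix depends on $X$. The proof restores exact independence on a small random subset of the observations and shows that this subset carries its share of the uncertainty about $y$.

**Theorem 1.** *Suppose Assumption LM holds and fix $\alpha\in(0,1)$.*

*(a) For every $n$, $\mathbb P[\beta_0\in\mathrm{CS}_\alpha]\ge1-\alpha e^{1/n}$. If $K_2=0$, the coverage is at least $1-\alpha$.*

*(b) If Condition E holds, then*
$$
\sqrt n(\hat\beta-\beta_0)=O_p(1),\qquad \sup_{b\in\mathrm{CS}_\alpha}\sqrt n\,\|b-\beta_0\|=O_p(1).
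$$

Part (a) is the standard property of conditional inference, and part (b) is the contribution. Combining it with Lemma 1 and (2) gives the following.

**Corollary 1.** *Suppose Assumption LM holds, $W_1$ is as in Example 1, and all choice probabilities lie in $[p,1-p]$ for some $p\in(0,1/2)$. If*
$$
\limsup\Big\{\frac{K_1}{n}\log\Big(1+\frac{rn}{K_1}\Big)+\frac{5K_2\log n}{n}\Big\}<\mathsf H(p),
$$
*then the conclusions of Theorem 1(b) hold.*

The condition holds whenever $K_1/n$ and $(K_2\log n)/n$ are below constants that depend only on $r$ and $p$. No restriction is placed on leverage, connectivity, minimum degree or cycle structure.

In the two-way model with $K_2=0$ and average degree $\bar d$, the condition reads $(2/\bar d)\log(1+\bar d)<\mathsf H(p)$. Thus $\bar d\ge6$ suffices for $p=0.4$, and $\bar d\ge19$ suffices for $p=0.1$. The parameter $\beta_0$ is then estimated at the parametric rate although the typical fixed effect appears in a bounded number of observations.

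### 3.2 Asymptotic Distribution and Standard Errors

We next ask how much information is lost by conditioning. Define
$$
\mu_i=\Lambda(x_i'\beta_0+g_i),\quad \varepsilon_i=y_i-\mu_i,\quad \omega_i=\mu_i(1-\mu_i),\quad h_i=\frac{\mathbb E[\omega_ix_i]}{\mathbb E[\omega_i]},\quad v_i=x_i-h_i,
$$
$$
\Psi_n=\sum_{1\le i\le n}v_i\varepsilon_i,\qquad \Gamma_n=\frac1n\sum_{1\le i\le n}\mathbb E[\omega_iv_iv_i'].
$$
The sum $\Psi_n$ is the score for $\beta_0$ after projecting out the score for each $g_i$. Hence $\Gamma_n$ is the usual semiparametric information in the partially linear logit model.

**Lemma 3.** *If Assumption LM holds, then $\mathbb E\|\mathbb E[\Psi_n\mid X,S]\|^2\le C\log N_n$, where $C$ depends only on $B$.*

Thus $\log N_n$ plays the part of the $K$ degrees of freedom lost in the linear model. Let $H=[h_1,\dots,h_n]'$, let $\bar H$ be its orthogonal projection on $\operatorname{col}(W)$, and set $\chi_n=\|H-\bar H\|_F^2/n$.

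**Theorem 2.** *Suppose Assumption LM holds.*

*(a) $\mathbb E[J_n]/n\succeq\Gamma_n-C(\log N_n/n)^{1/2}I_d$, where $C$ depends only on $B$.*

*(b) If $\log N_n=o(n)$, $\chi_n\to0$ and $\liminf\lambda_{\min}(\Gamma_n)>0$, then*
$$
\sqrt n(\hat\beta-\beta_0)=\Gamma_n^{-1}\Psi_n/\sqrt n+o_p(1),\qquad \Gamma_n^{1/2}\sqrt n(\hat\beta-\beta_0)\to_d\mathcal N(0,I_d),
$$
*and $\hat\Gamma_n=-\nabla^2\ell(\hat\beta)/n$ satisfies $\hat\Gamma_n-\Gamma_n\to_p0$.*

By (2), $\log N_n=o(n)$ whenever $K_1=o(n)$ and $K_2=o(n/\log n)$. The number of observations per fixed effect may therefore diverge arbitrarily slowly. In part (b) the estimator attains the Cramér–Rao bound, because the information for $\beta_0$ in the parametric model (1) is $n\Gamma_n+O(n\chi_n)$.

The condition $\chi_n\to0$ asks the controls to approximate $h_i$ in mean square, at no particular rate. It is natural for series terms. It is restrictive in two-way models with $\beta_0\ne0$, where $h_i$ is typically nonlinear in the effects. Theorem 1 and Theorem 2(a) do not use it.

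## 4 Limits and Computation

### 4.1 An Impossibility Result

In the linear model, discrete and continuous controls can be treated alike. In the logit model they cannot. The next theorem shows that Condition E cannot be replaced by the requirement that $K/n$ and the leverages be small, even in a randomized experiment.

**Theorem 3.** *Let $d=1$ and let the $x_i$ be i.i.d. uniform on $\{0,1\}$. There is an absolute constant $C$ with the following property. For all positive integers $T$ and $K$, and $n=KT$, there is an $n\times K$ matrix $W$, with entries in $[0,1]$ and leverages at most $4/T$, such that every estimator $\tilde\beta$ satisfies*
$$
\sup_{\beta_0\in[1/2,1],\ \gamma\in[0,1]^K}\mathbb P\big[|\tilde\beta-\beta_0|\ge\exp(-C4^T)\big]\ge\frac12 .
$$

For fixed $T=n/K$, no estimator is uniformly consistent. For $T\le\frac12\log\log n$, no estimator converges at any polynomial rate. The allowance of order $n/\log n$ continuous controls in Corollary 1 is therefore optimal up to a logarithmic factor. The proof is a quantitative version of the linear independence arguments for non-identification in short panels (Chamberlain, 2010; Bonhomme, 2012).

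### 4.2 Computation

In general, evaluating $\ell$ involves a sum with exponentially many terms. In the two-way model with $K_2=0$, the following standard reduction turns that sum into a permanent.

Replace observation $i$ by two vertices, one for each of its nodes, and join them by an edge of weight $\exp(b'x_i)$. For a node $k$ with $n_k$ observations, of which $s_k$ equal one, add $n_k-s_k$ further vertices. Join each of these by unit-weight edges to the $n_k$ vertices already made for node $k$. The new graph is bipartite. Setting $u_i=1$ when the edge of observation $i$ is used maps its perfect matchings onto $\mathcal F$, with $\prod_k(n_k-s_k)!$ matchings for each $u$. Up to this known factor, the denominator of $Q_b$ is thus the permanent of a nonnegative matrix of order at most $2n$.

Jerrum, Sinclair and Vigoda (2004) give a randomized algorithm that approximates such a permanent within a factor $e^{\pm\epsilon}$, with probability $1-\delta$. Its running time is polynomial in the input size, $1/\epsilon$ and $\log(1/\delta)$. Since $\ell$ is $n$-Lipschitz, it suffices to search a grid of mesh $n^{-2}$ in $\{\|b\|\le\log n\}$. Under Condition E, the two-way estimator is therefore computable in randomized polynomial time. We do not claim that this algorithm is fast in practice.

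## 5 Conclusion

Root-$n$ estimation with proportionally many controls extends from the linear model to the logit model with arbitrary fixed effects. Conditioning takes the place of partialling out, and the entropy of the sufficient statistic takes the place of the number of regressors.

Three questions remain open. When $K\propto n$ we obtain the rate and exact confidence sets, but not a limiting distribution. For continuous controls there is a gap between $n/\log n$ and $n/\log\log n$. Finally, regressors with no idiosyncratic variation, such as functions of node attributes alone, are not covered.

## 6 Appendix: Proofs

Below, $C$ is a generic constant and "w.p.a.1" means with probability approaching one. We write $P(y\mid\cdot)$ for a conditional probability mass function evaluated at the realized value.

**Preliminaries.** If $S(u)=S(\tilde u)$, then $W_1'(u-\tilde u)=0$ and $\|U'(u-\tilde u)\|\le n^{-5/2}$. Hence
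$$
|f'(u-\tilde u)|\le1/n\quad\text{for every } f\in\operatorname{col}(W)\text{ with }\|U'f\|\le n. \tag{3}
$$
Let $Q^*_b(u)\propto\exp(b'X'u+g'u)$ on $\mathcal F$, and let $\ell^*(b)=\log Q_b^*(y)$. Then $Q^*_{\beta_0}$ is the law of $y$ given $(X,S)$. By (3),
$$
e^{-1/n}\le Q_b^*(u)/Q_b(u)\le e^{1/n},\qquad |\ell^*(b)-\ell(b)|\le1/n, \tag{4}
$$
and $Q_b^*=Q_b$ if $K_2=0$.

**A random subset.** Let $G_i$ be the law of $x_i$. Let $p_i(\cdot\mid x)$ and $p_i(\cdot)$ be the conditional and marginal mass functions of $y_i$. Both $\log\Lambda$ and $\log(1-\Lambda)$ are 1-Lipschitz. So, whatever the value of $g_i$,
$$
\lambda^{-1}\le p_i(a\mid x)/p_i(a)\le\lambda,\qquad\lambda=e^{2B}.
$$
Fix $\rho\in(0,1/(4\lambda)]$. Given $(X,y)$, put each $i$ in a set $A$ independently with probability $k_i(x_i,y_i)$, where
$$
k_i(x,a)=\rho\,p_i(a)/p_i(a\mid x)\in[\rho/\lambda,\ \rho\lambda].
$$
Then $\mathbb P[i\in A,\ x_i\in dx,\ y_i=a]=\rho\,G_i(dx)\,p_i(a)$. It follows that $|A|$ is binomial$(n,\rho)$ and that the following property holds.

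> **(I)** Given $A$, the variables $x_i$ and $y_i$, $i\in A$, are mutually independent with laws $G_i$ and $p_i$, and are independent of the observations outside $A$.

The set $A$ is used only in the proofs.

**Proof of Lemma 1.** We have $\ell^*(\beta_0)=\log P(y\mid X)-\log P(S\mid X)$. The first term is a sum of independent variables with total mean $-\mathcal E_n$. Their second moments are bounded, because $p\log^2p$ is bounded on $(0,1]$. So this term equals $-\mathcal E_n+O_p(\sqrt n)$.

Since $S$ takes at most $N_n$ values, $\mathbb P[P(S\mid X)\le e^{-\sqrt n}/N_n]\le e^{-\sqrt n}$. By (4), $\ell(\beta_0)\le-\mathcal E_n+\log N_n+O_p(\sqrt n)$. ∎

**Proof of Lemma 2.** Choose $\rho$ so small that $\mathsf H(2\rho)\le\kappa/4$. Then at most $e^{n\mathsf H(2\rho)}\le e^{\kappa n/4}$ subsets of $\{1,\dots,n\}$ have size at most $2\rho n$.

*Step 1: reveal a few outcomes.* Let $m=\lceil\sqrt n\rceil$. Let $j_1,j_2,\dots$ be uniform on $\{1,\dots,n\}$, independent of each other and of everything else. Put $I_k=(j_1,\dots,j_k)$, and let $\Sigma_k$ be the covariance matrix of $y$ given $(X,A,S,I_k,y_{I_k})$.

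Because $y_j$ is binary, learning it lowers the conditional variance of $y_i$ on average by $\Sigma_{k,ij}^2/\Sigma_{k,jj}\ge4\Sigma_{k,ij}^2$, with the convention $0/0=0$. Hence
$$
\mathbb E\operatorname{tr}\Sigma_k-\mathbb E\operatorname{tr}\Sigma_{k+1}\ge\frac4n\,\mathbb E\|\Sigma_k\|_F^2 .
$$
Since $\operatorname{tr}\Sigma_0\le n/4$, some nonrandom $k<m$ has $\mathbb E\|\Sigma_k\|_F^2\le n^2/(16m)$. Fix this $k$ and write $I=I_k$, $\Sigma=\Sigma_k$ and $\mathcal G=\sigma(X,A,S,I,y_I)$. Then
$$
\|\Sigma\|_F=o_p(n). \tag{5}
$$

*Step 2: two conditional draws disagree in many places.* Let $\tilde y$ be a conditionally independent copy of $y$ given $\mathcal G$, and let $\Delta=\{i:y_i\ne\tilde y_i\}$. By Bayes' rule,
$$
P(y\mid\mathcal G)\le P(y\mid X,S)\big/P(A,y_I\mid X,S,I).
$$
The numerator is at most $e^{-\kappa n+1/n}$ w.p.a.1, by Condition E and (4).

For the denominator, note that $|A|\le2\rho n$ w.p.a.1. On that event, $(A,y_I)$ takes at most $2^me^{\kappa n/4}$ values. So the probability that $|A|\le2\rho n$ and the denominator is below $e^{-\kappa n/3}$ is at most $2^me^{-\kappa n/12}\to0$. Thus $P(y\mid\mathcal G)\le e^{-\kappa n/2}$ w.p.a.1.

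Now condition on $\mathcal G$ and $\tilde y$. At most $e^{\kappa n/4}$ vectors differ from $\tilde y$ in at most $2\rho n$ coordinates. Those among them with conditional mass at most $e^{-\kappa n/2}$ have total mass at most $e^{-\kappa n/4}$. Therefore $|\Delta|>2\rho n$ w.p.a.1.

*Step 3: many disagreements fall in $A$.* Write
$$
\pi(A\mid u)=\prod_{i\in A}k_i(x_i,u_i)\prod_{i\notin A}\{1-k_i(x_i,u_i)\}.
$$
Given $(X,I,y,\tilde y)$, the mass function of $A$ is proportional to
$$
\frac{\pi(A\mid y)\,\pi(A\mid\tilde y)}{\sum_u\mathbb P[y=u\mid X,S,I,y_I]\,\pi(A\mid u)} .
$$
Adding an index $i$ to $A$ multiplies every $\pi(A\mid u)$ by a number in $[\rho/\lambda,\,2\rho\lambda]$, and so does the same to the denominator. Given also the membership of all other indices, the odds that $i\in A$ are therefore at least
$$
(\rho/\lambda)^2/(2\rho\lambda)=\rho/(2\lambda^3).
$$
The corresponding probability is at least $\rho'=\rho/(4\lambda^3)$. Hence, given $(X,I,y,\tilde y)$, the count $|A\cap\Delta|$ stochastically dominates a binomial$(|\Delta|,\rho')$ variable.

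By Step 2, $|A\cap\Delta|>\rho\rho'n$ w.p.a.1. By Markov's inequality, the conditional probability of this event given $\mathcal G$ exceeds $1/2$ w.p.a.1. Since $\mathbb P[i\in\Delta\mid\mathcal G]=2\Sigma_{ii}$,
$$
\sum_{i\in A}\Sigma_{ii}=\tfrac12\,\mathbb E\big[\,|A\cap\Delta|\ \big|\ \mathcal G\big]\ge\rho\rho'n/4\quad\text{w.p.a.1.} \tag{6}
$$

*Step 4: the quadratic form.* Let $\mathcal H$ be generated by $A$, $(x_i)_{i\notin A}$, $S$, $I$ and $y_I$. By (I), given $\mathcal H$, the $x_i$ with $i\in A$ are independent with laws $G_i$ and are independent of $y$. In particular, $\Sigma$ is $\mathcal H$-measurable.

Write $X=X_0+V$, where row $i$ of $V$ is $(x_i-\mathbb E x_i)'$ for $i\in A$ and zero otherwise. Then $X_0$ is $\mathcal H$-measurable. Let $\Pi$ be the orthogonal projector on the column space of $\Sigma^{1/2}X_0$, and put $R=\Sigma^{1/2}(I_n-\Pi)\Sigma^{1/2}$. Then
$$
0\preceq R\preceq\Sigma,\qquad RX_0=0,\qquad \operatorname{tr}(\Sigma-R)\le d\|\Sigma\|_F .
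$$
It follows that $X'\Sigma X\succeq X'RX=V'RV$, and
$$
\mathbb E[V'RV\mid\mathcal H]=\sum_{i\in A}R_{ii}\mathbb V[x_i]\succeq c_0\Big(\sum_{i\in A}\Sigma_{ii}-d\|\Sigma\|_F\Big)I_d .
$$
Each entry of $V'RV$ is a bilinear form in independent, centered, bounded vectors. Its conditional variance is therefore at most $C\|R\|_F^2\le C\|\Sigma\|_F^2$.

Put $c=c_0\rho\rho'/10$. By (5), (6) and Chebyshev's inequality,
$$
\mathbb V[X'y\mid\mathcal G]=X'\Sigma X\succeq2cnI_d\quad\text{w.p.a.1.}
$$
The conditional probability of this event given $(X,S)$ exceeds $1/2$ w.p.a.1. By the law of total variance, $J_n\succeq\mathbb E[X'\Sigma X\mid X,S]\succeq cnI_d$ w.p.a.1. ∎

**Proof of Theorem 1.** (a) Regard the integral defining $\mathrm{CS}_\alpha$, at $b=\beta_0$, as a function of $y\in\mathcal F$. It has mean one under $Q_{\beta_0}$, so it reaches $1/\alpha$ with $Q_{\beta_0}$-probability at most $\alpha$. For the classical interval, each tail excludes $\beta_0$ with $Q_{\beta_0}$-probability at most $\alpha/2$. Now apply (4).

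(b) Let $L(\tau)=\ell^*(\beta_0+\tau/\sqrt n)-\ell^*(\beta_0)$. Let $\mathbb P_\tau$ be the law of the data with $\beta_0$ replaced by $\beta_0+\tau/\sqrt n$, holding $g$ and the $G_i$ fixed. Each observation's likelihood ratio lies within $e^{\pm\|\tau\|/\sqrt n}$. So for fixed $\tau$, the chi-square divergences between $\mathbb P_\tau$ and $\mathbb P$ are bounded in both directions, and the two sequences are mutually contiguous.

*Local boundedness.* Under $\mathbb P_\tau$, $e^{-L(\tau)}$ has mean one. By contiguity, $L(\tau)\ge-O_p(1)$ under $\mathbb P$. Concavity gives $L(\tau)\le-L(-\tau)$, and a concave function attains its minimum over a cube at a vertex. Hence on each compact set $L$ is bounded, and therefore Lipschitz, with $O_p(1)$ constants.

*Curvature.* Since $\ell$ is $n$-Lipschitz, contiguity shows that Condition E holds under $\mathbb P_\tau$ with $\kappa/2$ in place of $\kappa$. Apply Lemma 2 under $\mathbb P_\tau$, with $B+1$ in place of $B$, and use contiguity again. This gives a $c>0$, free of $\tau$, such that for each $\tau$,
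$$
\mathbb P[-\nabla^2L(\tau)\succeq cI_d]\to1 .
$$
Also $\nabla^2L\preceq0$ everywhere. Taylor's formula with integral remainder, Fubini's theorem and dominated convergence now give
$$
L(\tau)\le\tau'\nabla L(0)-c\|\tau\|^2/2+o_p(1)
$$
for each $\tau$. By the Lipschitz property, this holds uniformly on compact sets.

*Conclusion.* We have
$$
\mathbb E\|\nabla L(0)\|^2=\mathbb E\operatorname{tr}J_n/n\le\mathbb E\operatorname{tr}\mathbb V[X'y\mid X]/n\le1/4 .
$$
So for each $t>0$, with probability at least $1-16/(ct)^2-o(1)$, we have $L(\tau)\le-ct^2/4$ on the sphere $\|\tau\|=t$. On this event, concavity gives
$$
L(\tau)\le-ct\|\tau\|/4\qquad\text{for all }\|\tau\|\ge t. \tag{7}
$$
Together with (4), this proves the claim for $\hat\beta$.

At $b=\beta_0+\tau/\sqrt n$ with $\|\tau\|\ge t$, the integral defining $\mathrm{CS}_\alpha$ is at least
$$
e^{-L(\tau)-2/n}\int_{\|\sigma\|\le1}e^{L(\sigma)}\varphi(\sigma-\tau)\,d\sigma\ \ge\ \frac{e^{ct\|\tau\|/4}}{C(2+\|\tau\|)^{d+1}}\ \inf_{\|\sigma\|\le1}e^{L(\sigma)} .
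$$
The infimum does not depend on $t$ and is bounded away from zero in probability. For large $t$, with probability close to one, the right side therefore exceeds $1/\alpha$ for all $\|\tau\|\ge t$.

For the classical interval, let $b>\beta_0$. The ratio $Q_b(u)/Q_{\beta_0}(u)$ increases with $X'u$, so $Q_b\{u:X'u\le X'y\}\le e^{\ell(b)-\ell(\beta_0)}$. The case $b<\beta_0$ is symmetric, and (7) completes the proof. ∎

**Proof of Lemma 3.** Write $v_i\varepsilon_i=t_i(x_i,y_i)$. Then $\mathbb E[t_i\mid x_i]=0$ and $\mathbb E[t_iy_i]=\mathbb E[\omega_iv_i]=0$, so also $\mathbb E[t_i\mid y_i]=0$.

Take $\rho=1/(4\lambda)$ and put $\phi_i=t_i/k_i$, which is bounded. Since $\phi_i(x,a)p_i(a)=t_i(x,a)p_i(a\mid x)/\rho$, the two zero conditional means become
$$
\sum_a\phi_i(x,a)p_i(a)=0,\qquad\int\phi_i(x,a)\,G_i(dx)=0 .
$$
Hence $\phi_i(x,a)=f_i(x)\{a-p_i(1)\}$, where $\|f_i\|\le C$ and $\int f_i\,dG_i=0$.

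The sum $\tilde\Psi=\sum_{i\in A}\phi_i(x_i,y_i)$ satisfies $\mathbb E[\tilde\Psi\mid X,y]=\Psi_n$. Let $m_i=\mathbb E[y_i\mid A,y_{A^c},S]$. By Jensen's inequality and (I),
$$
\begin{aligned}
\mathbb E\|\mathbb E[\Psi_n\mid X,S]\|^2&\le\mathbb E\|\mathbb E[\tilde\Psi\mid X,A,y_{A^c},S]\|^2\\
&=\mathbb E\Big\|\sum_{i\in A}f_i(x_i)\{m_i-p_i(1)\}\Big\|^2\le C\,\mathbb E\sum_{i\in A}\{m_i-p_i(1)\}^2 .
\end{aligned}
$$
The cross terms vanish because, given $(A,y)$, the $f_i(x_i)$ with $i\in A$ are independent and centered.

Now condition on $(A,y_{A^c})$, and let $\mathsf I$ denote mutual information under this conditional law. The $y_i$ with $i\in A$ are independent with laws $p_i$. Pinsker's inequality and the chain rule give
$$
2\sum_{i\in A}\mathbb E[\{m_i-p_i(1)\}^2\mid A,y_{A^c}]\le\sum_{i\in A}\mathsf I(y_i;S)\le\mathsf I(y_A;S)\le\log N_n .\qquad∎
$$

**Proof of Theorem 2.** Let $\varepsilon=(\varepsilon_1,\dots,\varepsilon_n)'$ and $D=\nabla\ell^*(\beta_0)=X'\varepsilon-\mathbb E[X'\varepsilon\mid X,S]$.

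(a) We have $\mathbb E[DD']=\mathbb E[J_n]$ and $\mathbb E[X'\varepsilon\Psi_n']=\mathbb E[\Psi_n\Psi_n']=n\Gamma_n$. By Lemma 3, $\mathbb E\|X'\varepsilon\|^2\le n/4$ and the Cauchy–Schwarz inequality,
$$
\|\mathbb E[D\Psi_n']-n\Gamma_n\|\le C(n\log N_n)^{1/2}.
$$
Take expectations in $DD'\succeq D\Psi_n'+\Psi_nD'-\Psi_n\Psi_n'$.

(b) Write $X'\varepsilon=\Psi_n+\bar H'\varepsilon+(H-\bar H)'\varepsilon$. The columns of $\bar H$ lie in $\operatorname{col}(W)$ and have norm at most $\sqrt n$. By (3), each coordinate of $\bar H'\varepsilon$ is therefore within $1/n$ of its conditional mean given $(X,S)$. The last term has second moment at most $n\chi_n/4$. By Lemma 3,
$$
\mathbb E\|D-\Psi_n\|^2\le C(\log N_n+n\chi_n+1)=o(n). \tag{8}
$$

Let $\mu_i^\tau$, $h_i^\tau$ and $\Psi_n^\tau$ be the corresponding quantities under $\mathbb P_\tau$. The function $\log\Lambda'$ is 1-Lipschitz, so $h_i^\tau-h_i=O(n^{-1/2})$ uniformly in $i$. Hence (8) also holds under $\mathbb P_\tau$. By contiguity, $\nabla L(\tau)=\Psi_n^\tau/\sqrt n+o_p(1)$ under $\mathbb P$. Moreover,
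$$
\Psi_n^\tau-\Psi_n=-\sum_iv_i(\mu_i^\tau-\mu_i)-\sum_i(h_i^\tau-h_i)(y_i-\mu_i^\tau)=-\frac1{\sqrt n}\sum_i\omega_iv_ix_i'\tau+O_p(1).
$$
Since $\mathbb E[\omega_iv_ix_i']=\mathbb E[\omega_iv_iv_i']$, we obtain $\nabla L(\tau)=\Psi_n/\sqrt n-\Gamma_n\tau+o_p(1)$ for each $\tau$.

The function $s\mapsto\tau'\nabla L(s\tau)$ is monotone, so its integral over $[0,1]$ lies between its left and right Riemann sums. With (4), this gives
$$
\ell(\beta_0+\tau/\sqrt n)-\ell(\beta_0)=\tau'\Psi_n/\sqrt n-\tau'\Gamma_n\tau/2+o_p(1). \tag{9}
$$

We may pass to a subsequence along which $\Gamma_n$ converges. Concave functions that converge pointwise in probability converge uniformly on compact sets in probability (Pollard, 1991). So (9) is locally uniform, and concavity yields the expansion of $\hat\beta$. Asymptotic normality follows from the Lindeberg theorem, since $\Psi_n$ has bounded independent summands.

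Finally, consider the cumulant generating function of $\{X'(u-y)+\Psi_n\}/\sqrt n$ for $u\sim Q_{\beta_0}$. By (9) it equals $\tau'\Gamma_n\tau/2+o_p(1)$. Every subsequence has a further one along which this convergence is almost sure at all rational $\tau$, and hence at all $\tau$. Pointwise convergence of moment generating functions on $\mathbb R^d$ implies locally uniform convergence of their derivatives. The Hessian of the cumulant generating function at $\tau=\sqrt n(\hat\beta-\beta_0)=O_p(1)$ is $\hat\Gamma_n$. Thus $\hat\Gamma_n-\Gamma_n\to_p0$. ∎

**Proof of Theorem 3.** Let $M=3^T$, $a_t=M+3^{t-1}$ and $w_t=a_t/(2M)\in[1/2,1]$ for $t=1,\dots,T$. Take $W=I_K\otimes(w_1,\dots,w_T)'$, whose leverages are at most $4/T$.

For a block with coefficient $\theta$, define
$$
\Phi(b,\theta)=\bigotimes_{t=1}^T\big(1,\ \Lambda(\theta w_t),\ \Lambda(b+\theta w_t)\big)'\in\mathbb R^M .
$$
The probability of any outcomes in the block, given any values of its regressors, is a fixed linear function of $\Phi(b,\theta)$. It therefore suffices to find probability measures $\pi_0,\pi_1$ on $[0,1]$, and $\delta=2\exp(-C4^T)\le1/2$, such that
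$$
\int\Phi(1-\delta,\theta)\,d\pi_0=\int\Phi(1,\theta)\,d\pi_1 . \tag{10}
$$
Indeed, draw the coordinates of $\gamma$ independently from $\pi_0$ when $\beta_0=1-\delta$, and from $\pi_1$ when $\beta_0=1$. The data then have the same law in both cases. So $\tilde\beta$ errs by at least $\delta/2$ with probability at least $1/2$ in one of them.

Put $z=e^{\theta/(2M)}$ and $\zeta_t=z^{a_t}=e^{\theta w_t}$. The $t$th factor of $\Phi(1,\theta)$ is
$$
\frac{E\,(1,\zeta_t,\zeta_t^2)'}{(1+\zeta_t)(1+e\zeta_t)},\qquad E=\begin{pmatrix}1&1+e&e\\0&1&e\\0&e&e\end{pmatrix},
$$
and $E$ is invertible. By uniqueness of base-3 expansions, the $M$ integers $\sum_tk_ta_t$ with $k_t\in\{0,1,2\}$ are distinct. They are all smaller than $M_1=(2T+1)M$. Thus
$$
\Phi(1,\theta)=E^{\otimes T}Z(\theta)/q(\theta),
$$
where $Z(\theta)$ lists $M$ distinct powers of $z$ of degree below $M_1$, and $1\le q(\theta)\le C^T$ on $[0,1]$.

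Let $\theta_1,\dots,\theta_{M_1}\in[0,1]$ correspond to the nodes $z_l=1+l/(2MM_1)$. The absolute values of the coefficients of each Lagrange polynomial for these nodes sum to at most $(6MM_1)^{M_1}$. Hence for any $\xi\in\mathbb R^M$, solving a Vandermonde system gives a signed measure $\sigma$ on the $\theta_l$ with
$$
\int\Phi(1,\theta)\,d\sigma=\xi,\qquad\max_l|\sigma(\{\theta_l\})|\le C^T(6MM_1)^{M_1}\|\xi\|_\infty .
$$

Let $\pi_0$ be uniform on the $\theta_l$, and take $\xi=\int\{\Phi(1-\delta,\theta)-\Phi(1,\theta)\}\,d\pi_0$. Then $\|\xi\|_\infty\le T\delta$. The first coordinate of $\Phi$ equals one, so $\sigma$ has total mass zero.

Therefore $\pi_1=\pi_0+\sigma$ is a probability measure satisfying (10) as soon as $\delta\,TM_1C^T(6MM_1)^{M_1}\le1$. The logarithm of the factor multiplying $\delta$ is $O(T^23^T)=O(4^T)$, so the stated $\delta$ is admissible. ∎
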